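\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pr}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

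\title[Ding polystability and twisted K\"ahler--Einstein metrics]{Ding
polystability and twisted K\"ahler--Einstein metrics in big classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a big class on a projective manifold contains a K\"ahler--Einstein
current, twisted by a given positive current, if and only if it is Ding
polystable. Continuous automorphism groups and arbitrary klt singularities of the
twist are allowed, and it suffices to test stability on valuations inducing klt
degenerations of Fano type. Valuations of higher rational rank are indispensable:
we give a twist on $\pr^1\times\pr^1$ which is stable against every divisor and
every test configuration, but for which the equation has no solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Fano manifold carries a K\"ahler--Einstein metric exactly when it is
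K-polystable \cite{CDS,Tian,Ber}. This form of the Yau--Tian--Donaldson
correspondence is sharp in two respects. It allows holomorphic vector fields, and
it asks only for positivity of a numerical invariant, with no uniform lower bound.

The correspondence has since been studied on manifolds $X$ with $-K_X$ merely
\emph{big}. The main theorem of Dervan--Reboulet \cite{DR} is that a
K\"ahler--Einstein metric on such a manifold forces Ding semistability, and that a
unique one forces uniform Ding stability. Darvas--Zhang \cite{DZ} considered the
more general equation
\begin{equation}\label{KE}
\Ric \omega=\omega+\eta,\qquad \omega\in\alpha,
\end{equation}
where $\alpha$ is a big class and $\eta\in c_1(X)-\alpha$ is a closed positive
current, and solved it when the stability threshold $\delta$ exceeds $1$.
Li--Sun--Wang--Zhou \cite{LSWZ} recently showed that $\delta>1$ is equivalent to
\emph{unique} solvability. Since solvability implies $\delta\geq1$, the remaining
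case is $\delta=1$. It contains all solvable examples with vector fields, whose
treatment is raised as a problem in \cite{DZ}.

The goal of this paper is to settle that case. To a quasi-monomial valuation $v$
on $X$ we attach the number
\[
\beta(v)=A(v)-v(\eta)-S(v),
\]
where $A$ is the log discrepancy, $v(\eta)$ is the Lelong number of $\eta$ along
$v$, and $S$ is the expected vanishing order of $\alpha$. We call
$(X,\alpha,\eta)$ \emph{Ding polystable} if $\beta\geq0$, with equality only for
\emph{product} valuations, namely those induced by a holomorphic vector field
$\xi$ with $\iota_\xi\eta=0$. A valuation is \emph{special} if it degenerates some
log Fano pair $(X,\Delta)$ to a klt log Fano pair. We assume throughout that the
sum of $\eta$ and a current with minimal singularities in $\alpha$ is klt, which
is necessary for \eqref{KE} to have a solution. Precise definitions are given in
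Sections \ref{sec:prelim} and \ref{sec:poly}.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety, let $\alpha$ be a big class, and let
$\eta\in c_1(X)-\alpha$ be a closed positive current satisfying the klt
assumption. The following are equivalent:
\begin{enumerate}[(i)]
\item $\alpha$ contains an $\eta$-twisted K\"ahler--Einstein current;
\item $(X,\alpha,\eta)$ is Ding polystable;
\item $\beta(v)\geq0$ for every special valuation $v$, with equality only if $v$
is a product valuation;
\item the Ding functional is coercive modulo automorphisms.
\end{enumerate}
\end{theorem}

For general $\eta$ this appears to be new even when $X$ is Fano and $\alpha$ is
ample. The passage from (ii) to (iii) rests on a finite generation theorem, which
holds although $\eta$ need not be algebraic in any sense.

\begin{theorem}\label{fg}
If $\beta\geq0$, then every quasi-monomial valuation $v$ with $\beta(v)=0$ is
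special.
\end{theorem}

For log Fano pairs, Liu--Xu--Zhuang \cite{LXZ} deduce from finite generation that
it is enough to consider divisorial valuations, and hence test configurations.
This last step fails for currents, so Theorem \ref{main} cannot be improved in
that direction.

\begin{theorem}\label{example}
Let $X=\pr^1\times\pr^1$ and $\alpha=\frac12c_1(X)$. There is a klt positive
current $\eta\in\frac12c_1(X)$, smooth and strictly positive on $(\C^*)^2$, such
that:
\begin{enumerate}[(i)]
\item $\beta(v)>0$ for every non-trivial divisorial valuation $v$;
\item every non-trivial normal ample test configuration for $(X,\alpha)$ has
positive twisted Ding invariant;
\item $\alpha$ contains no $\eta$-twisted K\"ahler--Einstein current.
\end{enumerate}
\end{theorem}

The main analytic step is a slope formula in which an infimum over valuations is
\emph{attained} (Proposition \ref{slope}). It shows that, under semistability, a
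geodesic ray of zero Ding slope is exactly the ray of a single quasi-monomial
valuation. This rigidity takes the place of a uniform stability hypothesis. One
further point needs care: the automorphism group of $(X,\eta)$ need not be
algebraic, so we work modulo a real vector space of vector fields rather than an
algebraic torus.

\subsection*{Related work}
When $\eta=0$, the existence problem was already understood. Xu \cite{Xu23} showed
that semistability produces a klt anticanonical model, to which
\cite{Ber,Li,LXZ} apply (see also \cite[Section 6]{DZ}), and divisorial valuations
then suffice. For a general current there is no log Fano pair to which one can
reduce. For ample $\alpha$, smooth twists are treated in \cite{DS,RS}, and
arbitrary klt twists under a uniform hypothesis in \cite{BBJ}. The criteria of
\cite{DZ26}, for twists of any sign, and of \cite{Tru}, for prescribed
singularities, likewise require $\delta>1$. Quasi-monomial valuations computing
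the untwisted threshold of a big line bundle are found in \cite{Peng,KL}.

We use several ideas from elsewhere. The construction of a destabilising ray, and
its comparison with the test curve of a valuation, come from \cite{BBJ,DZ}.
Working modulo a group follows \cite{DaRu,Li,CC}, and the compactness argument for
valuations is modelled on \cite{JM}. The proof of Theorem \ref{fg} adapts the
construction of complements in \cite{BLX,LXZ}, together with the way an ample
divisor is split off in \cite{Xu23}. The preprint \cite{LSWZ} is used only for the
equality case in (i)$\Rightarrow$(ii), and through this in Theorem \ref{example}.

\section{Finite-energy spaces and valuations}\label{sec:prelim}

This section fixes notation and states the results we take from the literature.
We write $n=\dim X$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{Preliminaries}
Let $\theta\in\alpha$ be a smooth form, let $\theta_u=\theta+dd^cu$, and let
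$V_\theta$ be the largest non-positive $\theta$-psh function. Fix a smooth volume
form $dV$ of mass one and a quasi-psh function $\psi$ with
$\eta=\Ric(dV)-\theta+dd^c\psi$, and put $\mu=e^{-\psi}dV$. The klt assumption
reads $\int_Xe^{-V_\theta}d\mu<\infty$.

By openness \cite{GZ}, a convex combination of $\theta_{V_\theta}+\eta$ with a
small multiple of a K\"ahler current in $c_1(X)$ is a klt K\"ahler current. Nadel
vanishing then gives $H^q(X,\mathcal O_X)=0$ for $q>0$. Hence $H^{1,1}(X,\R)$ is
spanned by classes of line bundles, and $G=\Aut^0(X)$ is a linear algebraic group.

Let $(\cE^1,d_1)$ be the metric space of $\theta$-psh functions of finite energy.
Let $E$ be the Monge--Amp\`ere energy, normalised by $E(V_\theta)=0$ and
$E(u+c)=E(u)+c$. The \emph{Ding functional} is
\[
D=L-E,\qquad L(u)=-\log\int_Xe^{-u}d\mu .
\]
For $u\in\cE^1$, we call $\theta_u$ an \emph{$\eta$-twisted K\"ahler--Einstein
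current} if $\langle\theta_u^n\rangle$ is a constant multiple of $e^{-u}\mu$. A
\emph{subgeodesic} is a path $u_t$ for which
$(x,z)\mapsto u_{\operatorname{Re}z}(x)$ is $\theta$-psh. The following facts are
standard.

\begin{enumerate}
\item[(P1)] \cite{BEGZ,BBGZ,DDL2} The energy $E$ is increasing, continuous along
monotone sequences and $L^1$-upper semicontinuous. The sets
$\{\sup u\leq C,\ E(u)\geq-C\}$ are $L^1$-compact. If $u\leq u'$, then
$d_1(u,u')=E(u')-E(u)$. Moreover $|E(u)|\leq d_1(V_\theta,u)$ and
$\sup u\leq C(1+d_1(V_\theta,u))$, and $d_1$-convergence implies
$L^1$-convergence.
\item[(P2)] \cite{DDL1,DDL2} Any $u_0,u_1\in\cE^1$ are joined by a
\emph{geodesic}, the largest subgeodesic with boundary values at most $u_0,u_1$.
It has constant $d_1$-speed, and $E$ is affine along it. If the endpoints have
minimal singularities, then $|u_t-u_s|\leq|t-s|\sup|u_1-u_0|$.
\item[(P3)] The functional $L$ is finite on $\cE^1$ \cite[Proposition 2.5]{DZ},
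continuous there in the $L^1$-topology \cite{DK,GZ}, and convex along
subgeodesics \cite{BP}.
\item[(P4)] \cite{BBGZ,BEGZ}, \cite[Section 5]{DZ} The potentials of twisted
K\"ahler--Einstein currents are exactly the minimisers of $D$, and they have
minimal singularities.
\end{enumerate}

If $u_j\to u$ in $L^1$ and $E(u_j)\to E(u)$, then $d_1(u_j,u)\to0$. Indeed,
$w_j=(\sup_{k\geq j}u_k)^*$ decreases to $u$, and
$d_1(u_j,u)\leq2E(w_j)-E(u_j)-E(u)$.

\begin{theorem}[{Li--Sun--Wang--Zhou \cite[Theorem B]{LSWZ}}]\label{BM}
Let $(u_t)_{0\leq t\leq T}$ be the geodesic between the potentials of two twisted
K\"ahler--Einstein currents. There is a holomorphic vector field $\xi$ with
$\iota_\xi\eta=0$ whose flow $(\sigma_z)_{z\in\C}$ satisfies
$\sigma_t^*\theta_{u_t}=\theta_{u_0}$ for $t\in[0,T]$ and
$\sigma_{is}^*\theta_{u_0}=\theta_{u_0}$ for $s\in\R$.
\end{theorem}

\subsection{Rays and test curves}
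A \emph{ray} is a subgeodesic $(u_t)_{t>0}$ in $\cE^1$ such that
$u_t\leq V_\theta+Ct$ and $u_t\to V_\theta$ in $L^1$ as $t\to0$. By (P1), the
second condition follows from the first if $E(u_t)\geq0$ for all $t$. The Legendre
transform
\[
\hat u_\tau=\inf_{t>0}(u_t-t\tau)
\]
is non-positive, and is either $\theta$-psh or identically $-\infty$. It is
concave and decreasing in $\tau$, and $u_t=\sup_\tau(\hat u_\tau+t\tau)$. We write
$L\{u\}=\lim_{t\to\infty}L(u_t)/t$, which is finite by convexity and the upper
bound on $u_t$.

\begin{theorem}[{Darvas--Zhang \cite[Theorem 1.4, Section 3]{DZ}, after
\cite{RWN}}]\label{testcurves}\leavevmode
\begin{enumerate}[(i)]
\item Every ray satisfies
$L\{u\}=\sup\{\tau:\int_Xe^{-\hat u_\tau}d\mu<\infty\}$.
\item Let $f_\tau\in\PSH(X,\theta)\cup\{-\infty\}$ be concave, decreasing and
upper semicontinuous in $\tau$, with $f_\tau=V_\theta$ for $\tau\leq0$ and
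$f_\tau\equiv-\infty$ for $\tau\gg0$. Suppose that $f_\tau$ dominates every
non-positive $\theta$-psh function at least as singular as itself. Then
$u_t=\sup_\tau(f_\tau+t\tau)$ is a geodesic ray with $\hat u_\tau=f_\tau$, and
\[
E(u_t)=\frac{t}{\vol(\alpha)}\int_0^\infty\!\!\int_X
\langle\theta_{f_\tau}^n\rangle\,d\tau .
\]
\end{enumerate}
\end{theorem}

\subsection{Valuations}
Let $\Val$ be the space of real valuations on $X$ with finite log discrepancy $A$,
including the trivial valuation. Its topology is the weakest making
$v\mapsto v(\fb)$ continuous for every non-zero ideal sheaf $\fb$. The sets
$\{A\leq C\}$ are compact, $A$ is lower semicontinuous, and each $v$ is the limit
of a net of divisorial valuations $v_i$ with $A(v_i)\to A(v)$; see \cite{JM} and
\cite[Appendix A]{BoJ}.

For $f$ quasi-psh, with multiplier ideals $\J(kf)$, set
$v(f)=\lim_kk^{-1}v(\J(kf))$. For $v=\ord_F$ this is the generic Lelong number
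along $F$, and
\begin{equation}\label{approx}
0\leq v(f)-k^{-1}v(\J(kf))\leq k^{-1}A(v).
\end{equation}
This is proved for divisorial $v$ in \cite[Appendix B]{BBJ}, and it extends to
$\Val$ by the approximation just described. Thus $v\mapsto v(f)$ is continuous on
each set $\{A\leq C\}$. By approximation again, $v(f)$ is additive, positively
homogeneous and decreasing in $f$, it depends only on the singularity type, and
$v(\max(f,f'))=\min(v(f),v(f'))$.

We use the valuative criterion of integrability \cite[Theorem B.5]{BBJ}:
\begin{equation}\label{crit}
e^{-f}\in L^1\iff\text{there is $\eps>0$ with $v(f)\leq(1-\eps)A(v)$ for all
divisorial $v$}.
\end{equation}
The inequality then holds on all of $\Val$. Put $v(\eta)=v(\psi)$ and
$A_\eta(v)=A(v)-v(\eta)$. The klt assumption and Skoda's integrability theorem
give $\eps_0,C>0$ such that
\begin{equation}\label{klt}
A_\eta(v)-v(V_\theta)\geq\eps_0A(v),\qquad
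v(f)\leq CA(v)\quad\text{for all }f\in\PSH(X,\theta).
\end{equation}

\begin{lemma}\label{qm}
For every $v\in\Val$ there is a quasi-monomial valuation $w$ such that
$A(w)\leq A(v)$ and $w(f)\geq v(f)$ for all quasi-psh $f$.
\end{lemma}

\begin{proof}
We may assume that $v$ is non-trivial. The ideals $\fb_m=\{v\geq m\}$ form a
graded sequence whose log canonical threshold is at most $A(v)$. By Xu's theorem
\cite[Theorem 1.1]{Xu20}, the threshold equals $A(w)/w(\fb_\bullet)$ for some
quasi-monomial $w$. Scale $w$ so that $w(\fb_\bullet)=\inf_m w(\fb_m)/m=1$. Then
$A(w)\leq A(v)$. For any ideal $\fb$ we have
$\fb^m\subset\fb_{\lfloor mv(\fb)\rfloor}$, so $w(\fb)\geq v(\fb)$. Apply this to
$\fb=\J(kf)$.
\end{proof}

\subsection{Vector fields}\label{sec:vf}
Fix a $G$-linearised very ample line bundle $H$ whose section ring
$\bigoplus R_m$ is generated in degree one. Let $\xi$ be a holomorphic vector
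field with flow $\sigma_z$. We call $\xi$ \emph{hyperbolic} if $R_1$, and hence
every $R_m$, has a basis $(s_j)$ with
\[
\sigma_z^*s_j=e^{-\lambda_jz/2}s_j,\qquad\lambda_j\in\R .
\]
Let $\wt_\xi(s)$ be the least weight $\lambda_j$ occurring in $s\in R_m$. Then
$v_\xi(s/s')=\wt_\xi(s)-\wt_\xi(s')$ defines a valuation, which is trivial only if
$\xi=0$.

Let $\fg=\{\xi:\iota_\xi\eta=0\}$. This is a complex vector space of vector fields
whose flows preserve $\eta$. Choose a real subspace $\fa\subset\fg$ which is
maximal among those consisting of commuting hyperbolic fields. The closure $K$ of
$\exp(i\fa)$ is a compact torus preserving $\eta$.

Write $\alpha$ as a real combination of $G$-linearised line bundles. From now on,
$\theta$ is the curvature of $K$-invariant smooth metrics on them. Pulling back
metrics gives an action $u\mapsto g^*u+h_g$ of $G$ on $\PSH(X,\theta)$. Here $h_g$
is a smooth cocycle vanishing for $g\in K$, and $g^*\theta=\theta+dd^ch_g$. Since
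non-pluripolar products are invariant under biholomorphisms,
\[
\chi(g)=E(g^*u+h_g)-E(u)
\]
does not depend on $u$. So $\chi$ is a homomorphism, and it is continuous because
$\chi(g)\leq\sup h_g$. We use the normalised action
\[
g\cdot u=g^*u+h_g-\chi(g),
\]
which preserves $E$ and $d_1$.

If $g$ preserves $\eta$, the measures $e^{-g\cdot u}\mu$ and $g^*(e^{-u}\mu)$ have
the same Ricci current. Their ratio is therefore a constant, and it does not
depend on $u$. Hence $\mu$ is $K$-invariant, and for $\xi\in\fg$ there is
$\kappa(\xi)\in\R$ with
\begin{equation}\label{futaki}
D(\sigma_t\cdot u)=D(u)+\kappa(\xi)t\qquad(u\in\cE^1,\ t\in\R).
\end{equation}

\begin{definition}
Let $\cE_0^K$ be the set of $K$-invariant $u\in\cE^1$ with $E(u)=0$, and put
$\|u\|=\inf_{g\in\exp\fa}d_1(V_\theta,g\cdot u)$. We say that $D$ is
\emph{coercive modulo automorphisms} if $D(u)\geq\eps\|u\|-C$ on $\cE_0^K$ for
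some $\eps,C>0$.
\end{definition}

\section{Ding polystability}\label{sec:poly}

We now define the stability notions and prove Theorem \ref{fg}.

\subsection{Ding polystability}
For $v$ quasi-monomial and $\tau\in\R$, let
\[
V_{v,\tau}=\big(\sup\{f\in\PSH(X,\theta):f\leq0,\ v(f)\geq\tau\}\big)^* .
\]
Let $T(v)$ be the supremum of the $\tau$ for which this family is non-empty. It is
finite by \eqref{klt}.

\begin{lemma}\label{envelope}
If $V_{v,\tau}\not\equiv-\infty$, then $v(V_{v,\tau})\geq\tau$. The family
$f_\tau=V_{v,\tau}$ satisfies the hypotheses of Theorem \ref{testcurves}(ii).
\end{lemma}

\begin{proof}
The candidates are closed under maxima, so by Choquet's lemma a sequence of
candidates $f_j$ increases almost everywhere to $V_{v,\tau}$. Fix $k$. Strong
openness \cite{GZ} gives $\J(kV_{v,\tau})=\J(kf_j)$ for large $j$, so
\eqref{approx} gives $v(V_{v,\tau})\geq\tau-A(v)/k$. This proves the first claim.

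It follows that $V_{v,\tau}$ is the largest candidate, which gives the domination
property. Concavity follows by taking convex combinations. The decreasing limit of
$V_{v,\tau'}$ as $\tau'\nearrow\tau$ is either $-\infty$ or a candidate for
$\tau$, which gives upper semicontinuity.
\end{proof}

We set
\[
S(v)=\frac1{\vol(\alpha)}\int_0^{T(v)}\!\!\int_X
\langle\theta_{V_{v,\tau}}^n\rangle\,d\tau,\qquad
\beta(v)=A_\eta(v)-S(v).
\]
If $v=\ord_F$, with $F$ a prime divisor on a smooth model $\pi\colon Y\to X$, the
inner integral is $\vol(\pi^*\alpha-\tau F)$. So $S(v)$ is the usual expected
vanishing order.

Suppose that $v$ and $v'$ are monomial in the same coordinates, and that the
ratios of their weights lie in $[c^{-1},c]$. Then $c^{-1}v\leq v'\leq cv$ on
ideals, and hence on quasi-psh functions. Monotonicity of masses \cite{WN} gives
\begin{equation}\label{compare}
c^{-1}S(v)\leq S(v')\leq cS(v).
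\end{equation}
Thus $S$ and $\beta$ are the continuous extensions of their values on divisorial
valuations to the interior of each cone of monomial valuations. In particular,
for rational $\alpha$ our $S$ agrees with that of \cite{BlJ}.

For $v=\ord_F$, consider the Okounkov body of $\pi^*\alpha$ for a flag beginning
with $F$ \cite{LM}. Its first coordinate ranges over $[v(V_\theta),T(v)]$ and has
mean value $S(v)$. The barycentre of an $n$-dimensional convex body lies at least
$1/(n+1)$ of the width away from each supporting hyperplane, so
\begin{equation}\label{okounkov}
0<S(v)-v(V_\theta)\leq n\,(T(v)-S(v)).
\end{equation}

\begin{definition}
A \emph{product valuation} is one of the form $v_\xi$, with $\xi\in\fg$
hyperbolic. We say that $(X,\alpha,\eta)$ is \emph{Ding semistable} if
$\beta(v)\geq0$ for all quasi-monomial $v$, or equivalently for all divisorial
$v$. It is \emph{Ding polystable} if, in addition, $\beta$ vanishes only on
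product valuations.
\end{definition}

\subsection{Special valuations}

\begin{definition}
A quasi-monomial valuation $v$ is \emph{special} if there is a log Fano pair
$(X,\Delta)$ such that
$\operatorname{gr}_v\bigoplus_mH^0(X,-mr(K_X+\Delta))$ is finitely generated, for
$r$ sufficiently divisible, and the induced degeneration $(X_v,\Delta_v)$ is klt.
The trivial valuation counts as special.
\end{definition}

For a $\Q$-divisor $\Theta$ we write $A_\Theta(v)=A(v)-v(\Theta)$. A
\emph{complement for $v$} is an effective $\Q$-divisor $\Xi$ such that
$K_X+\Xi\sim_\Q0$, the pair $(X,\Xi)$ is log canonical, and $A_\Xi(v)=0$. We need
two results from birational geometry.

\begin{theorem}[{Liu--Xu--Zhuang \cite[Theorem 4.2]{LXZ}}]\label{thmLXZ}
Let $(X,\Delta)$ be log Fano, and let $v$ be monomial on a log smooth model
$(Y,\Sigma)$ over $(X,\Delta)$. Suppose that $\Delta+\Gamma$ is a complement for
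$v$, where $\Gamma\geq0$. Suppose also that the strict transform of $\Gamma$ on
$Y$ dominates an effective ample $\Q$-divisor containing no stratum of $\Sigma$.
Then $v$ is special.
\end{theorem}

\begin{theorem}[{Birkar \cite[Theorem 1.7]{Bir}}]\label{birkar}
Given $n$ and a finite set $I\subset[0,1]\cap\Q$, there is an integer $N$ with the
following property. Let $(Z,\Lambda)$ be a projective log canonical pair of
dimension $n$, with $Z$ of Fano type, $-(K_Z+\Lambda)$ nef, and coefficients in
$I\cup\{1-1/m:m\geq1\}$. Then there is $\Lambda^+\geq\Lambda$ with
$(Z,\Lambda^+)$ log canonical and $N(K_Z+\Lambda^+)\sim0$.
\end{theorem}

For the rest of this section, $(X,\alpha,\eta)$ is Ding semistable and $v$ is a
non-trivial quasi-monomial valuation with $\beta(v)=0$. The first lemma removes
the transcendental data at the cost of an arbitrarily small error.

\begin{lemma}\label{almost}
Let $B$ be an effective divisor on $X$. There is a rational $a>0$, together with
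$\Q$-divisors $\Theta\geq aB$, such that each $(X,\Theta)$ is log Fano and
$A_\Theta(v)$ is arbitrarily small.
\end{lemma}

\begin{proof}
Take $H_0\in|H|$ not containing the centre of $v$. For a big class $M$ put
\[
s(M)=\vol(M)^{-1}\int_0^\infty\vol(M-t(B+H_0))\,dt>0,
\]
and fix a rational $a$ with $0<2a<s(\alpha)$. Let $\eps\in(0,\frac12)$ be
rational.

\emph{Approximating $\alpha$.} Let $M$ be a big $\Q$-line bundle within distance
$\eps$ of $\alpha$, with $\alpha-M$ ample, and let $S_M$ be its $S$-invariant.
Monotonicity of the volume gives $\vol(M)S_M(w)\leq\vol(\alpha)S(w)$ for all
divisorial $w$. As $M\to\alpha$, continuity of the volume and \eqref{compare} give
$s(M)\to s(\alpha)$ and $S_M(v)\to S(v)$.

For $m$ divisible, choose a basis of $H^0(X,mM)$ compatible with both the
filtration by $v$ and the filtration by order of vanishing along $B+H_0$. This is
possible for any two filtrations \cite[Lemma 3.1]{AZ}. Let $\Pi\sim_\Q M$ be the
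average of the divisors of the basis elements, divided by $m$. By
\cite[Sections 2 and 3]{BlJ}, as $m\to\infty$ we have $v(\Pi)\to S_M(v)$ and
$\Pi\geq(s(M)-o(1))(B+H_0)$. Moreover $w(\Pi)\leq(1+o(1))S_M(w)$ uniformly in $w$
\cite[Corollary 3.6]{BlJ}. Taking first $M$ close to $\alpha$ and then $m$ large,
we obtain
\[
\Pi\geq2a(B+H_0),\qquad v(\Pi)\geq S(v)-\eps,\qquad
w(\Pi)\leq(1+\eps)S(w)
\]
for all divisorial $w$.

\emph{Approximating $\eta$.} Choose line bundles $P_k$ such that the classes
$c_1(P_k)-k\{\eta\}$ are K\"ahler and bounded. By Nadel vanishing and
Castelnuovo--Mumford regularity, $\mathcal O(K_X+P_k+nH)\otimes\J(k\psi)$ is
globally generated. Let $Z_k$ be the divisor of a general section. By
\eqref{approx} and semistability, every non-trivial divisorial $w$ satisfies
\[
A(w)-(1-\eps)w(\Pi)-k^{-1}w(\J(k\psi))\geq A_\eta(w)-(1-\eps^2)S(w)>0 .
\]
By Bertini's theorem, $(X,(1-\eps)\Pi+k^{-1}Z_k)$ is klt for $k\geq2$.

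Set $\Theta=(1-\eps)\Pi+k^{-1}Z_k-aH_0$. Then $\Theta\geq aB$ and $(X,\Theta)$ is
klt. The class of $-(K_X+\Theta)$ is $aH+O(\eps+k^{-1})$, which is ample for small
$\eps$ and large $k$. Finally, $v(H_0)=0$ and \eqref{approx} give
\[
A_\Theta(v)\leq A(v)-(1-\eps)(S(v)-\eps)-v(\eta)+k^{-1}A(v)
=\beta(v)+O(\eps+k^{-1}).\qedhere
\]
\end{proof}

\begin{lemma}\label{exact}
With $B$ and $a$ as in Lemma \ref{almost}, there is a complement $\Xi\geq aB$ for
$v$.
\end{lemma}

\begin{proof}
Let $N$ be given by Theorem \ref{birkar} for the coefficients of $aB$. On a
suitable log smooth model, $v=v_\gamma$ is monomial with rationally independent
weights $\gamma\in\R_{>0}^r$. Fix $c\in(0,1)$ with $4cA(v)<1/(N+1)$.

By Kronecker's theorem, $\{q\gamma:q\geq1\}$ is dense modulo $\mathbb Z^r$. Hence
there are integer vectors $b_0,\dots,b_r$ and real numbers $q_i\geq1$ such that
the vectors $b_i-q_i\gamma$ approximate the vertices of a small simplex around the
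origin. We can thus arrange that $|b_{ij}-q_i\gamma_j|\leq c\gamma_j$ for all
$i,j$, and that $\gamma$ is a non-negative combination of the $b_i$. Each
$v_{b_i}$ is a positive integer multiple of $\ord_{F_i}$ for a prime divisor $F_i$
over $X$.

For $\Theta$ as in Lemma \ref{almost} we have $v(\Theta)\leq A(v)$, and so
\[
A_\Theta(F_i)\leq A_\Theta(v_{b_i})\leq(q_i+c)A(v)-(q_i-c)v(\Theta)
\leq q_iA_\Theta(v)+2cA(v).
\]
We can therefore choose $\Theta$ with $A_\Theta(F_i)<1/(N+1)$ for all $i$.

By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism
$X'\to X$, with $X'$ $\Q$-factorial, extracting exactly those $F_i$ which are
exceptional over $X$. The crepant pullback $\Theta'$ of $\Theta$ is effective and
klt, and $-(K_{X'}+\Theta')$ is nef and big. So $X'$ is of Fano type, and there is
a klt boundary $\Theta^+\geq\Theta'$ with $K_{X'}+\Theta^+\sim_\Q0$.

Let $\Lambda$ be the smallest divisor on $X'$ which dominates the strict transform
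of $aB$ and has coefficient at least $1-1/(N+1)$ along every $F_i$. Then
$\Lambda\leq\Theta^+$, so $-(K_{X'}+\Lambda)$ is $\Q$-linearly equivalent to an
effective divisor. A minimal model programme for this divisor \cite{BCHM} ends
with a model $X''$ of Fano type on which $-(K_{X''}+\Lambda'')$ is nef. The pair
$(X'',\Lambda'')$ is klt, since $\Lambda''$ is dominated by the pushforward of
$\Theta^+$.

Apply Theorem \ref{birkar} on $X''$, and let $\Lambda^+$ be the crepant transform
on $X'$ of the resulting boundary. Then $(X',\Lambda^+)$ is log canonical and
$N(K_{X'}+\Lambda^+)\sim0$. The negativity lemma gives $\Lambda^+\geq\Lambda$. The
coefficient of $F_i$ in $\Lambda^+$ lies in $\frac1N\mathbb Z$ and exceeds
$1-1/N$, so it equals $1$.

Let $\Xi\geq aB$ be the pushforward of $\Lambda^+$ to $X$. It is a complement for
each $v_{b_i}$. The function $b\mapsto A_\Xi(v_b)$ is convex, homogeneous and
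non-negative, and it vanishes at every $b_i$. Hence it vanishes at $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
Lemma \ref{exact} gives a complement $\Xi_0\geq a_0H_0$ for $v$, with $H_0$ ample
and $a_0>0$. Let $\pi\colon Y\to X$ be a projective log resolution of $(X,\Xi_0)$,
and let $\Sigma$ be the union of the exceptional divisors and the strict transform
of the support of $\Xi_0$. Since $A_{\Xi_0}(v)=0$, the valuation $v$ is monomial on
$(Y,\Sigma)$. Let $Q$ be a general very ample divisor on $Y$. Lemma \ref{exact}
gives a second complement $\Xi_1\geq a_1\pi_*Q$ for $v$.

For small rational $s>0$, put
\[
\Delta=(1-s)(\Xi_0-a_0H_0),\qquad\Gamma=(1-s)a_0H_0+s\Xi_1 .
\]
The pair $(X,\Delta)$ is klt because $X$ is smooth, and
$-(K_X+\Delta)\sim_\Q(1-s)a_0H_0+s\Xi_0$ is ample. Also $(Y,\Sigma)$ is a log
smooth model over $(X,\Delta)$. The divisor $\Delta+\Gamma=(1-s)\Xi_0+s\Xi_1$ is a
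complement for $v$, and the strict transform of $\Gamma$ dominates $sa_1Q$. Theorem
\ref{thmLXZ} applies.
\end{proof}

\section{Asymptotics of the Ding functional and the main theorem}

In this section we compare arbitrary rays with those defined by valuations, and
deduce Theorem \ref{main}.

\subsection{The ray of a valuation}
For $v$ quasi-monomial, define
\[
\rho^v_t=\sup_\tau\,(V_{v,\tau}+t\tau)-tS(v).
\]
By Lemma \ref{envelope} and Theorem \ref{testcurves}, this is a geodesic ray with
\begin{equation}\label{rayfacts}
E(\rho_t^v)=0,\qquad|\rho^v_t-V_\theta|\leq Ct,\qquad
\sup_X\rho^v_t=t(T(v)-S(v)).
\end{equation}
Its Legendre transform at $\tau$ is $V_{v,\tau+S(v)}$. Consequently, every
$\theta$-psh function $f$ satisfies
\begin{equation}\label{recover}
v(f)-S(v)=\sup\{\tau:f+t\tau\leq\rho^v_t+O(1)\text{ on }X\times(0,\infty)\}.
\end{equation}

The next lemma shows that the ray remembers the valuation. This is where bigness
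is essential.

\begin{lemma}\label{identify}\leavevmode
\begin{enumerate}[(i)]
\item If every $\rho_t^v$ is $K$-invariant, then $v$ is $K$-invariant.
\item Let $\xi$ be hyperbolic, with flow $\sigma_z$. If
$\rho^v_t-\sigma_{-t}\cdot V_\theta$ is bounded uniformly in $t>0$, then
$v=v_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a non-zero rational function as $s/s'$, with $s,s'\in R_m$. Let $f_0$ be the
potential of a K\"ahler current in $\alpha$. For small $\eps>0$, the functions
$f=f_0+\eps\log|s|^2$ and $f'=f_0+\eps\log|s'|^2$ are $\theta$-psh, and
$v(f)-v(f')=\eps\,v(s/s')$.

In (i), \eqref{recover} gives $v(k^*f)=v(f)$ and $v(k^*f')=v(f')$ for $k\in K$.
Hence $v(k^*(s/s'))=v(s/s')$.

In (ii), applying $\sigma_t$ to the inequality in \eqref{recover} gives
\[
v(f)-S(v)=-\limsup_{t\to\infty}t^{-1}\sup_X\sigma_t\cdot f,
\]
and similarly for $f'$. The difference between the supremum and the $dV$-mean is
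uniformly bounded on $\PSH(X,\theta)$. Therefore
\[
\sup_X\sigma_t\cdot f-\sup_X\sigma_t\cdot f'
=\eps\log\frac{\|\sigma_t^*s\|^2}{\|\sigma_t^*s'\|^2}+O(1)
=-\eps t\,v_\xi(s/s')+O(1)
\]
for any norm on $R_m$. It follows that $v(s/s')=v_\xi(s/s')$.
\end{proof}

\subsection{Slope formula for the Ding functional}

\begin{proposition}\label{slope}\leavevmode
\begin{enumerate}[(i)]
\item Every quasi-monomial $v$ satisfies $L\{\rho^v\}\leq\beta(v)$.
\item For every ray $u$, there are a quasi-monomial valuation $v$ and $c\in\R$
such that
\[
u_t\leq\rho^v_t+ct\quad\text{for all }t>0,\qquad L\{u\}=\beta(v)+c .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u$ be a ray. Put $\tau_0=L\{u\}$ and
$\tau^+=\sup\{\tau:\hat u_\tau\not\equiv-\infty\}$, so that
$\tau_0\leq\tau^+<\infty$. For $v\in\Val$, the function $g_v(\tau)=v(\hat u_\tau)$
is convex on the interval where $\hat u_\tau\not\equiv-\infty$. Taking suprema
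over this interval, define
\[
\varphi(v)=\sup_\tau\,(\tau-g_v(\tau)),\qquad F(v)=A_\eta(v)+\varphi(v).
\]

\emph{Step 1: $F\geq\tau_0$.} If $\tau<\tau_0$, then $e^{-\psi-\hat u_\tau}$ is
integrable by Theorem \ref{testcurves}(i). By \eqref{crit},
$A_\eta(v)\geq g_v(\tau)$, and so $F(v)\geq\tau$. For $u=\rho^v$ we have
$\varphi(v)\leq-S(v)$ by Lemma \ref{envelope}, which proves (i).

Now fix $\tau_1<\tau_0$. By \eqref{crit} there is $\eps_1>0$ such that, on $\Val$,
\begin{equation}\label{proper}
A_\eta(v)-g_v(\tau_1)\geq\eps_1A(v),\qquad\text{and hence}\qquad
F(v)\geq\eps_1A(v)+\tau_1 .
\end{equation}

\emph{Step 2: $\inf F=\tau_0$.} If $\tau_0=\tau^+$, the trivial valuation attains
this value. Otherwise take $\tau\in(\tau_0,\tau^+)$ and $\eps\in(0,\eps_1)$. Since
$e^{-\psi-\hat u_\tau}$ is not integrable, \eqref{crit} gives a non-trivial
divisorial $v$ with $A_\eta(v)-g_v(\tau)\leq\eps A(v)$. Any subgradient $p$ of
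$g_v$ at $\tau$ satisfies
\[
p\geq\frac{g_v(\tau)-g_v(\tau_1)}{\tau-\tau_1}
\geq\frac{(\eps_1-\eps)A(v)}{\tau-\tau_1}>0 .
\]
Rescale $v$ so that $p=1$. Then the supremum defining $\varphi(v)$ is attained at
$\tau$, and
\[
F(v)\leq\tau+\eps A(v)\leq\tau+\frac{\eps(\tau-\tau_1)}{\eps_1-\eps}.
\]
Let $\eps\to0$ and then $\tau\searrow\tau_0$.

\emph{Step 3: the infimum is attained.} By \eqref{proper}, it suffices to minimise
$F$ on a compact set $\{A\leq C\}$. On this set $A$ is lower semicontinuous,
$v(\eta)$ is continuous, and $\varphi$ is a supremum of continuous functions. So
$F$ is lower semicontinuous and has a minimiser. Replacing the minimiser by the
valuation given by Lemma \ref{qm} does not increase $F$. Hence there is a
quasi-monomial $v$ with $F(v)=\tau_0$.

\emph{Step 4: comparison.} We have $\hat u_\tau\leq0$ and
$v(\hat u_\tau)\geq\tau-\varphi(v)$, so $\hat u_\tau\leq V_{v,\tau-\varphi(v)}$.
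Taking inverse Legendre transforms gives $u_t\leq\rho^v_t+ct$, where
$c=S(v)+\varphi(v)$. Finally, $\tau_0=F(v)=\beta(v)+c$.
\end{proof}

\begin{corollary}\label{rigid}
Suppose that $(X,\alpha,\eta)$ is Ding semistable, and let $u$ be a ray with
$E(u_t)\geq0$ for all $t$. Then $L\{u\}\geq0$. If equality holds, then $u=\rho^v$
for a quasi-monomial valuation $v$ with $\beta(v)=0$.
\end{corollary}

\begin{proof}
Take $v$ and $c$ as in Proposition \ref{slope}. Then
$0\leq E(u_t)\leq E(\rho^v_t+ct)=ct$. Thus $L\{u\}=\beta(v)+c$ is a sum of two
non-negative terms. If both vanish, then $u_t\leq\rho_t^v$ and the two have the
same energy, so they coincide by (P1).
\end{proof}

\begin{corollary}\label{flow}
Suppose that $(X,\alpha,\eta)$ is Ding semistable, and let $\xi\in\fa$. Then $D$
is invariant under $\sigma_t$, we have $\beta(v_\xi)=0$, and
$\rho_t^{v_\xi}=\sigma_{-t}\cdot V_\theta$.
\end{corollary}

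\begin{proof}
The function $(x,z)\mapsto(\sigma_{-z}\cdot V_\theta)(x)$ is $\theta$-psh on
$X\times\C$, because $\chi(\sigma_z)$ is $\R$-linear in $z$. It depends only on
$\operatorname{Re}z$, because $\sigma_{is}\in K$. The cocycle property bounds it
above by $C|\operatorname{Re}z|$. So $t\mapsto\sigma_{\mp t}\cdot V_\theta$ are
rays of energy zero, and by \eqref{futaki} their slopes are $\mp\kappa(\xi)$.
Corollary \ref{rigid} gives $\kappa(\xi)=0$, and then
$\sigma_{-t}\cdot V_\theta=\rho_t^v$ with $\beta(v)=0$. By Lemma
\ref{identify}(ii), $v=v_\xi$.
\end{proof}

\subsection{Existence implies polystability}

\begin{theorem}\label{necessary}
If $\alpha$ contains a twisted K\"ahler--Einstein current, then $(X,\alpha,\eta)$
is Ding polystable.
\end{theorem}

\begin{proof}
Let $r_0$ be its potential, normalised by $E(r_0)=0$, and choose $C$ with
$|r_0-V_\theta|\leq C$. Fix a quasi-monomial $v$. We first construct a geodesic
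ray from $r_0$ parallel to $\rho^v$.

For $T\geq1$, let $(r^T_t)_{0\leq t\leq T}$ be the geodesic from $r_0$ to
$\rho_T^v-C$. By (P2) and \eqref{rayfacts}, these geodesics are uniformly
Lipschitz in $t$ and satisfy $|r^T_t-\rho_t^v|\leq C$. The lower bound
$r^T_t\geq\rho_t^v-C$ shows that they increase with $T$. Their regularised limit
$r_t$ is a subgeodesic starting at $r_0$, with
\[
|r_t-\rho^v_t|\leq C,\qquad E(r_t)=\lim_{T\to\infty}(-Ct/T)=0 .
\]
It is a geodesic, since on each interval it lies below the geodesic with the same
endpoints and has the same energy.

The function $D(r_t)$ is convex and is minimal at $t=0$. Its slope at infinity is
$L\{\rho^v\}\leq\beta(v)$. Hence $\beta(v)\geq0$.

Suppose that $\beta(v)=0$. Then $D(r_t)$ is constant, so every $\theta_{r_t}$ is
twisted K\"ahler--Einstein. Theorem \ref{BM} gives a vector field $\xi_T\in\fg$
for each interval $[0,T]$. We show that it is hyperbolic and independent of
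$T\geq1$.

The stabiliser $G_0\subset G$ of $\theta_{r_0}$ is compact. Otherwise, a sequence
$g_j\in G_0$ would converge, on the complement of a hyperplane section of
$X\subset\pr(R_1^*)$, to a map with image in a hyperplane. The $g_j$ preserve
$\langle\theta_{r_0}^n\rangle$, so this measure would be carried by a hyperplane
section. This contradicts its absolute continuity.

Give $R_1$ a $G_0$-invariant Hermitian product. Since $i\xi_T$ lies in the Lie
algebra of $G_0$, the field $\xi_T$ acts self-adjointly, and so is hyperbolic. The
time-one maps of $\xi_T$ and $\xi_{T'}$ both pull $\theta_{r_1}$ back to
$\theta_{r_0}$, so they differ by an element of $G_0$. They act as positive
self-adjoint operators on $R_1$, so uniqueness of the polar decomposition gives
$\xi_T=\xi_{T'}=:\xi$.

Thus $\sigma_t^*\theta_{r_t}=\theta_{r_0}$ for all $t\geq0$. Comparing energies
gives $r_t=\sigma_{-t}\cdot r_0$, so $|\rho^v_t-\sigma_{-t}\cdot V_\theta|\leq2C$.
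By Lemma \ref{identify}(ii), $v=v_\xi$.
\end{proof}

\subsection{Polystability implies coercivity}
A product valuation determines its vector field only up to conjugation, so we need
an averaging argument.

\begin{lemma}\label{average}
Every $K$-invariant product valuation has the form $v_\xi$ with $\xi\in\fa$.
\end{lemma}

\begin{proof}
Let $v=v_\zeta$, with $\zeta\in\fg$ hyperbolic. The subspaces
$\{\wt_\zeta\geq\lambda\}$ form a flag in $R_m$ which depends only on $v$, and
which is therefore preserved by $K$. Hence, for $k\in K$, the field
$\operatorname{Ad}_k\zeta\in\fg$ preserves this flag and acts on each graded piece
by the same scalar as $\zeta$. The same holds for the average
$\xi=\int_K\operatorname{Ad}_k\zeta\,dk\in\fg$.

These scalars are real and distinct, so $\xi$ is hyperbolic and
$\wt_\xi=\wt_\zeta$. Thus $v=v_\xi$. Since $\xi$ commutes with $K$, it commutes
with $\fa$, and maximality of $\fa$ gives $\xi\in\fa$.
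\end{proof}

\begin{theorem}\label{coercive}
If $(X,\alpha,\eta)$ is Ding polystable, then $D$ is coercive modulo
automorphisms.
\end{theorem}

\begin{proof}
Suppose not. Then there are $u^j\in\cE_0^K$ with $D(u^j)\leq\|u^j\|/j-j$. By
Corollary \ref{flow}, $D$ is invariant under $\exp\fa$. By (P1) and (P3), it is
bounded below on $d_1$-bounded sets. Hence $\|u^j\|\to\infty$. After translating
by $\exp\fa$, we may assume that
\[
T_j:=d_1(V_\theta,u^j)\leq\|u^j\|+1/j .
\]
Let $(u_t^j)_{0\leq t\leq T_j}$ be the unit speed geodesic from $V_\theta$ to
$u^j$. It lies in $\cE_0^K$. By convexity in $t$, (P1) and (P3),
\[
u^j_t\leq V_\theta+Ct,\qquad L(u_t^j)\leq(1-t/T_j)L(V_\theta)+t/j .
\]

For $t$ in a bounded interval, the $u_t^j$ lie in an $L^1$-compact set. Pointwise
convexity in $t$ then makes the paths $t\mapsto u_t^j\in L^1$ locally
equi-Lipschitz on $(0,\infty)$. By the Arzel\`a--Ascoli theorem, a subsequence
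converges in $L^1$, for every $t$, to a $K$-invariant subgeodesic $u_t$. By (P1)
and (P3),
\[
u_t\leq V_\theta+Ct,\qquad E(u_t)\geq0,\qquad L(u_t)\leq L(V_\theta).
\]
So $u$ is a ray with $L\{u\}\leq0$, and Corollary \ref{rigid} gives $u=\rho^v$
with $\beta(v)=0$.

By polystability, $v$ is a product valuation, and by Lemma \ref{identify}(i) it is
$K$-invariant. Lemma \ref{average} and Corollary \ref{flow} now give
$u_1=\sigma_{-1}\cdot V_\theta$, where $\sigma_z$ is the flow of some $\xi\in\fa$.
Moreover $E(u_1)=0=E(u_1^j)$, so $d_1(u_1^j,u_1)\to0$. Therefore
\[
\|u^j\|\leq d_1(V_\theta,\sigma_1\cdot u^j)=d_1(u_1,u^j)
\leq d_1(u_1,u_1^j)+T_j-1\leq\|u^j\|-1+o(1),
\]
a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{necessary} and \ref{coercive} give
(i)$\Rightarrow$(ii)$\Rightarrow$(iv), and (ii)$\Rightarrow$(iii) is immediate.

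\emph{(iv)$\Rightarrow$(i).} Since $D$ is bounded below on $\cE_0^K$,
\eqref{futaki} shows that it is invariant under $\exp\fa$. So it has a
$d_1$-bounded minimising sequence in $\cE_0^K$. By (P1) and (P3), an $L^1$-limit
$u$ of a subsequence minimises $D$ among all $K$-invariant elements of $\cE^1$.

Let $f$ be continuous and $K$-invariant, and let $P(u+sf)$ be the largest
$\theta$-psh function below $u+sf$. It is $K$-invariant, and $L$ is increasing, so
\[
s\longmapsto L(u+sf)-E(P(u+sf))
\]
is minimal at $s=0$. The second term has derivative
$\vol(\alpha)^{-1}\int f\langle\theta_u^n\rangle$ at $s=0$
\cite[Lemma 4.2]{BBGZ}. Hence the probability measures
$\vol(\alpha)^{-1}\langle\theta_u^n\rangle$ and $e^{L(u)-u}\mu$ agree on
$K$-invariant functions. Both are $K$-invariant, so they are equal.

\emph{(iii)$\Rightarrow$(ii).} By Theorem \ref{fg}, it suffices to prove
semistability. We deform the data to the threshold of semistability, in the spirit
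of \cite{BLZ}. Let
\[
\lambda=\inf_v\frac{A_\eta(v)-v(V_\theta)}{S(v)-v(V_\theta)},
\]
where $v$ runs over non-trivial divisorial valuations. By \eqref{klt} and
\eqref{okounkov}, $\lambda>0$. Semistability means $\lambda\geq1$, so suppose that
$\lambda<1$.

Put $\alpha'=\lambda\alpha$ and $\eta'=\eta+(1-\lambda)\theta_{V_\theta}$. The
triple $(X,\alpha',\eta')$ satisfies the klt assumption, and its invariant is
\[
\beta'(v)=\big(A_\eta(v)-v(V_\theta)\big)-\lambda\big(S(v)-v(V_\theta)\big).
\]
It is therefore Ding semistable. There are two cases.

Suppose first that $\beta'(v)=0$ for some non-trivial quasi-monomial $v$. By
Theorem \ref{fg} applied to the new triple, $v$ is special. But
\[
\beta(v)=(1-\lambda^{-1})\big(A_\eta(v)-v(V_\theta)\big)<0,
\]
which contradicts (iii).

Otherwise the new triple is Ding polystable, and by Corollary \ref{flow} its space
$\fa$ is zero. Theorem \ref{coercive} and (P1) then give $\eps>0$ such that its
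Ding functional satisfies $D'(u)\geq\eps\sup_Xu-C$ on all potentials of energy
zero. Evaluate this on the ray of a divisorial valuation $v$. Proposition
\ref{slope}(i), \eqref{rayfacts} and \eqref{okounkov} give
\[
\beta'(v)\geq\eps\lambda\,(T(v)-S(v))
\geq\frac{\eps\lambda}{n}\big(S(v)-v(V_\theta)\big),
\]
which contradicts the definition of $\lambda$.
\end{proof}

\begin{remark}
If the twisted K\"ahler--Einstein current is unique, then $\exp\fa$ lies in its
compact stabiliser, so $\fa=0$ and (iv) is ordinary coercivity. For $\eta=0$, this
is the property from which Dervan--Reboulet \cite{DR} derive uniform Ding
stability through their slope formulas.
\end{remark}

\section{Divisors and test configurations do not suffice}

We end by proving Theorem \ref{example}. Let $X=\pr^1\times\pr^1$, with toric
boundary $\partial X$, and let $\alpha=c_1(\mathcal O(1,1))$. On the open torus put
$y=(\log|z_1|^2,\log|z_2|^2)$. For $a\in\R^2$, let $v_a$ be the toric valuation
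with $v_a(z_i)=a_i$.

First take $\eta_0=\frac12[\partial X]$. The product of two round spheres, each
divided by a rotation of order two, is $\eta_0$-twisted K\"ahler--Einstein. The
vector fields annihilating $\eta_0$ are the toric ones. So by Theorem \ref{main}
and Corollary \ref{flow}, the invariant $\beta_0$ of $(X,\alpha,\eta_0)$ is
non-negative, and it vanishes exactly on the valuations $v_a$.

Now fix a unit vector $e\in\R^2$ of irrational slope, and set
\[
\phi(y)=\tfrac14\Big(\langle e,y\rangle+\sqrt{1+|y|^2}\Big),\qquad
\eta=\eta_0+dd^c\phi .
\]
The function $\phi$ is positive, has positive definite Hessian, and satisfies
$|\partial\phi/\partial y_i|<\frac12$. On each of the four standard affine charts,
$\eta$ has the potential $\frac12(\pm y_1\pm y_2)+\phi(y)$. This is a convex
increasing function of the logarithms of the moduli of the coordinates, and so is
psh. Hence $\eta$ is a positive current, smooth and strictly positive on the
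torus. In particular $\fg=0$.

\begin{proof}[Proof of Theorem \ref{example}]
Since $\phi\geq0$, the current $\eta$ is klt and $v(\eta)\leq v(\eta_0)$ for all
$v$. Thus $\beta\geq\beta_0\geq0$, and $\beta$ can vanish only on toric
valuations. For rational $a$, we compute the Lelong number along $y=-ta$ and find
\[
\beta(v_a)=v_a(\eta_0)-v_a(\eta)=\lim_{t\to\infty}\frac{\phi(-ta)}t
=\tfrac14\big(|a|-\langle e,a\rangle\big).
\]
By continuity, this holds for all $a\in\R^2$. So the non-trivial zeros of $\beta$
are exactly the positive multiples of $v_e$. They have rational rank two, which
proves (i). They are not product valuations, because $\fg=0$, so Theorem
\ref{main} gives (iii).

For (ii), let $(\mathcal X,\mathcal L)$ be a normal ample test configuration. Let
$u$ be its geodesic ray, and write $E(u_t)=ct$. The twisted Ding invariant is the
slope of $D$ along $u$ \cite[Section 5]{BBJ}. By Corollary \ref{rigid} applied to
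$u_t-ct$, it is non-negative, and if it vanishes then $u_t=\rho_t^v+ct$ with
$\beta(v)=0$.

If $v$ is trivial, then $u_t=V_\theta+ct$. The test configuration then has
vanishing non-Archimedean $J$-energy, and so is trivial \cite{BHJ}.

Otherwise $v$ is a positive multiple of $v_e$. For a non-zero section $s$ of
$\mathcal O(1,1)$, let $\tau(s)$ be the supremum of the $\tau$ with
$\log|s|^2+t\tau\leq u_t+O(1)$. By \eqref{recover}, $\tau(s)=v(s)-S(v)+c$. On the
other hand, $u$ defines a bounded metric on $\mathcal L$ near the central fibre
$\mathcal X_0$, with $t=-\log|w|^2$ for the coordinate $w$ on the base. Hence
\[
\tau(s)=\min_F\frac{\ord_F(\bar s)}{\ord_F(\mathcal X_0)}\in\Q,
\]
where $F$ runs over the components of $\mathcal X_0$ and $\bar s$ is the invariant
meromorphic extension of $s$. Taking $s=1,z_1,z_2$ shows that $v(z_1)$ and
$v(z_2)$ are rational, which contradicts the choice of $e$.
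\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AZ22]{AZ} H.~Abban, Z.~Zhuang, \emph{K-stability of Fano varieties via
admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[Ber16]{Ber} R.~Berman, \emph{K-polystability of $\Q$-Fano varieties
admitting K\"ahler--Einstein metrics}, Invent. Math. 203 (2016).

\bibitem[BBGZ13]{BBGZ} R.~Berman, S.~Boucksom, V.~Guedj, A.~Zeriahi, \emph{A
variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117
(2013).

\bibitem[BBJ21]{BBJ} R.~Berman, S.~Boucksom, M.~Jonsson, \emph{A variational
approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).

\bibitem[BP08]{BP} B.~Berndtsson, M.~P\u{a}un, \emph{Bergman kernels and the
pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).

\bibitem[Bir19]{Bir} C.~Birkar, \emph{Anti-pluricanonical systems on Fano
varieties}, Ann. of Math. 190 (2019).

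\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
\emph{Existence of minimal models for varieties of log general type}, J. Amer.
Math. Soc. 23 (2010).

\bibitem[BlJ20]{BlJ} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and
K-stability}, Adv. Math. 365 (2020).

\bibitem[BLX22]{BLX} H.~Blum, Y.~Liu, C.~Xu, \emph{Openness of K-semistability for
Fano varieties}, Duke Math. J. 171 (2022).

\bibitem[BLZ22]{BLZ} H.~Blum, Y.~Liu, C.~Zhou, \emph{Optimal destabilization of
K-unstable Fano varieties via stability thresholds}, Geom. Topol. 26 (2022).

\bibitem[BEGZ10]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi,
\emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[BHJ17]{BHJ} S.~Boucksom, T.~Hisamoto, M.~Jonsson, \emph{Uniform
K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst.
Fourier 67 (2017).

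\bibitem[BoJ23]{BoJ} S.~Boucksom, M.~Jonsson, \emph{A non-Archimedean approach to
K-stability, II}, J. Reine Angew. Math. 805 (2023).

\bibitem[CC21]{CC} X.~Chen, J.~Cheng, \emph{On the constant scalar curvature
K\"ahler metrics (II)}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CDS15]{CDS} X.~Chen, S.~Donaldson, S.~Sun, \emph{K\"ahler--Einstein
metrics on Fano manifolds I--III}, J. Amer. Math. Soc. 28 (2015).

\bibitem[DDL18a]{DDL1} T.~Darvas, E.~Di Nezza, C.~H.~Lu, \emph{On the singularity
type of full mass currents in big cohomology classes}, Compos. Math. 154 (2018).

\bibitem[DDL18b]{DDL2} T.~Darvas, E.~Di Nezza, C.~H.~Lu, \emph{$L^1$ metric
geometry of big cohomology classes}, Ann. Inst. Fourier 68 (2018).

\bibitem[DaR17]{DaRu} T.~Darvas, Y.~Rubinstein, \emph{Tian's properness
conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math.
Soc. 30 (2017).

\bibitem[DZ24]{DZ} T.~Darvas, K.~Zhang, \emph{Twisted K\"ahler--Einstein metrics
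in big classes}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[DZ26]{DZ26} T.~Darvas, K.~Zhang, \emph{Demailly--Koll\'ar continuity on
klt pairs, and applications to alpha and delta invariants}, arXiv:2608.23505.

\bibitem[DS16]{DS} V.~Datar, G.~Sz\'ekelyhidi, \emph{K\"ahler--Einstein metrics
along the smooth continuity method}, Geom. Funct. Anal. 26 (2016).

\bibitem[DK01]{DK} J.-P.~Demailly, J.~Koll\'ar, \emph{Semi-continuity of complex
singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci.
\'Ec. Norm. Sup\'er. 34 (2001).

\bibitem[DeR22]{DR} R.~Dervan, R.~Reboulet, \emph{Ding stability and
K\"ahler--Einstein metrics on manifolds with big anticanonical class},
arXiv:2209.08952.

\bibitem[GZ15]{GZ} Q.~Guan, X.~Zhou, \emph{A proof of Demailly's strong openness
conjecture}, Ann. of Math. 182 (2015).

\bibitem[JM12]{JM} M.~Jonsson, M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic
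invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem[KL26]{KL} D.~Kim, D.-W.~Lee, \emph{On the quasi-monomiality of the
$\alpha$- and $\delta$-invariants}, arXiv:2604.18465.

\bibitem[LM09]{LM} R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \emph{Convex bodies
associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Li22]{Li} C.~Li, \emph{G-uniform stability and K\"ahler--Einstein metrics
on Fano varieties}, Invent. Math. 227 (2022).

\bibitem[LSWZ26]{LSWZ} Y.~Li, H.~Sun, Z.~Wang, X.~Zhou, \emph{A solution to
Berndtsson's problem and uniqueness of twisted KE currents}, arXiv:2609.18141.

\bibitem[LXZ22]{LXZ} Y.~Liu, C.~Xu, Z.~Zhuang, \emph{Finite generation for
valuations computing stability thresholds and applications to K-stability}, Ann.
of Math. 196 (2022).

\bibitem[Pen25]{Peng} J.~Peng, \emph{Asymptotics of stability thresholds},
arXiv:2509.16458.

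\bibitem[RS21]{RS} J.~Ross, G.~Sz\'ekelyhidi, \emph{Twisted K\"ahler--Einstein
metrics}, Pure Appl. Math. Q. 17 (2021).

\bibitem[RWN14]{RWN} J.~Ross, D.~Witt Nystr\"om, \emph{Analytic test
configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).

\bibitem[Tia15]{Tian} G.~Tian, \emph{K-stability and K\"ahler--Einstein metrics},
Comm. Pure Appl. Math. 68 (2015).

\bibitem[Tru23]{Tru} A.~Trusiani, \emph{A relative Yau--Tian--Donaldson conjecture
and stability thresholds}, arXiv:2302.07213.

\bibitem[WN19]{WN} D.~Witt Nystr\"om, \emph{Monotonicity of non-pluripolar
Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann.
of Math. 191 (2020).

\bibitem[Xu23]{Xu23} C.~Xu, \emph{K-stability for varieties with a big
anticanonical class}, \'Epijournal G\'eom. Alg\'ebrique (2023).

\end{thebibliography}

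\end{document}
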